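\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Constant $\sigma_k$-curvature in the negative cone]{Smooth metrics of constant $\sigma_k$-curvature in the negative cone: existence on every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $2\leq k<n/2$, then every closed $n$-manifold carries a smooth metric of constant $\sigma_k$-curvature in the negative cone. In fact, any positive function can be prescribed. For $k=2$ the restriction on the dimension is sharp. For all $2\leq k\leq n$, we show that a smooth metric is a $C^1$ limit of smooth solutions if and only if it is a subsolution. It follows that the $\sigma_k$-Yamabe problem in the negative cone has a smooth solution for an open and $C^{1,\alpha}$-dense set of admissible conformal classes. The approximation theorem also holds in the positive cone. The proofs use Morse--Bott theory and convex integration in place of \textit{a priori} second derivative estimates.
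\end{abstract}

\maketitle

\section{Introduction}

In this paper, we construct smooth solutions to the $\sigma_k$-Yamabe equation in the negative cone on closed manifolds of arbitrary topology. Let $M$ be a smooth closed manifold of dimension $n\geq 3$, and let
\begin{equation*}
A_g=\frac{1}{n-2}\bigg(\Ric_g-\frac{R_g}{2(n-1)}g\bigg)
\end{equation*}
be the Schouten tensor of a metric $g$ on $M$. Given a positive function $\psi\in C^\infty(M)$, we look for $g$ such that
\begin{equation}\label{eq}
f\big(\lambda(-g^{-1}A_g)\big)=\psi,\quad \lambda(-g^{-1}A_g)\in\Gamma\quad\text{on }M.
\end{equation}
Here $\lambda$ denotes the vector of eigenvalues, and $(f,\Gamma)$ is as in \cite{CNS,D}:
\begin{align}
&\Gamma\subset\R^n\text{ is an open convex symmetric cone with }\Gamma_n^+\subseteq\Gamma\subseteq\Gamma_1^+,\label{c1}\\
&f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\text{ is symmetric, concave and homogeneous of degree one},\label{c2}\\
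&f>0\text{ and }f_{\lambda_i}>0\text{ in }\Gamma,\quad f=0\text{ on }\partial\Gamma.\label{c3}
\end{align}
The model case is $(\sigma_k^{1/k},\Gamma_k^+)$, where $\sigma_k$ is the elementary symmetric polynomial of degree $k$ and $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$. We call $g$ \textit{admissible} if $\lambda(-g^{-1}A_g)\in\Gamma$ on $M$, and a \textit{subsolution} if in addition $f(\lambda(-g^{-1}A_g))\geq\psi$. Every sufficiently small constant multiple of an admissible metric is a subsolution.

Within a conformal class, \eqref{eq} is an augmented Hessian equation, because
\begin{equation}\label{conf}
-A_{e^{2u}g}=-A_g+\nabla_g^2u+\tfrac12|du|_g^2\,g-du\otimes du.
\end{equation}
For $f=\sigma_k^{1/k}$ and constant $\psi$ this is the negative case of the problem introduced by Viaclovsky \cite{Via}. Starting from an admissible metric, Gursky \& Viaclovsky \cite{GV03} proved $C^1$ estimates, and Li \& Nguyen \cite{LN21} obtained a Lipschitz viscosity solution. Duncan \cite{D} showed that a $W^{2,p}$ estimate for suitable $p$ would give a smooth solution. For $k\geq2$, this leaves two basic questions:\medskip
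\begin{enumerate}
\item Which closed manifolds carry an admissible metric?\medskip
\item Does a manifold with an admissible metric carry a \textit{smooth} solution to \eqref{eq}?\medskip
\end{enumerate}
We answer the first question for $k<n/2$ and the second for every $k$. In both cases we allow the conformal class to vary.

We use two further conditions. The first is that $f$ is strictly concave, apart from its homogeneity: for symmetric matrices $X$ and $Y$,
\begin{equation}\label{strict}
\frac{d^2}{ds^2}\Big|_{s=0}f\big(\lambda(X+sY)\big)<0\quad\text{if }\lambda(X)\in\Gamma\text{ and }Y\notin\R X.
\end{equation}
The second concerns only the cone:
\begin{equation}\label{mu}
(-1,1,\dots,1)\in\Gamma.
\end{equation}

\noindent\textbf{Example 1:} The pair $(\sigma_k^{1/k},\Gamma_k^+)$ satisfies \eqref{mu} exactly when $k<n/2$, and it satisfies \eqref{strict} for $2\leq k\leq n$. Indeed, by \cite{Gar} we can write $\sigma_k(X+sY)=\sigma_k(X)\prod_{i=1}^k(1+s\kappa_i)$ with real $\kappa_i$. The derivative in \eqref{strict} is $-\sigma_k^{1/k}(X)$ times the variance of the $\kappa_i$. If all the $\kappa_i$ equal $\kappa$, then $\sigma_k$ is constant on the line through $X$ in the direction $Y'=Y-\kappa X$. Hence $\pm\lambda(Y')\in\overline{\Gamma_k^+}\subseteq\overline{\Gamma_2^+}$, which forces $Y'=0$.\medskip

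\noindent\textbf{Example 2:} Let $\Gamma=\{\sigma_1(\lambda)>\lambda_i\text{ for all }i\}$ and $f=(n-2)\prod_i(\sigma_1(\lambda)-\lambda_i)^{1/n}$. Then $g$ is admissible if and only if its Einstein tensor $E_g=\Ric_g-\frac12R_gg$ is positive definite, and \eqref{eq} reads $\det(g^{-1}E_g)=\psi^n$. Condition \eqref{strict} follows from the case $k=n$ of Example 1, and \eqref{mu} holds for $n\geq4$.\medskip

We can now state the existence theorem.

\begin{thm}\label{A}
Let $M$ be any closed manifold of dimension $n\geq4$, and suppose $(f,\Gamma)$ satisfies \eqref{c1}--\eqref{c3}, \eqref{strict} and \eqref{mu}. Then for every positive $\psi\in C^\infty(M)$, there is a smooth metric on $M$ solving \eqref{eq}. In particular, if $2\leq k<n/2$, then every closed $n$-manifold carries a smooth metric $g$ with
\begin{equation}\label{sk}
\sigma_k\big(\lambda(-g^{-1}A_g)\big)=1,\quad\lambda(-g^{-1}A_g)\in\Gamma_k^+.
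\end{equation}
\end{thm}

\begin{rmk}
For $k=2$ the condition $n\geq5$ is sharp. A $\Gamma_2^+$-admissible metric has $E_g>0$, which for $n=3$ means negative sectional curvature. For $n=4$, the Chern--Gauss--Bonnet formula shows that such a metric forces $\chi(M)>0$. Thus \eqref{sk} with $k=2$ has no solution on $T^3$ or $T^4$. By Example 2, Theorem \ref{A} also gives, on every closed manifold of dimension $n\geq4$, a metric whose Einstein tensor is positive definite with constant determinant. This too fails for $n=3$.
\end{rmk}

Theorem \ref{A} is a combination of two results. One says that, under \eqref{mu}, any conformal class becomes admissible after it is changed in an arbitrarily small set.

\begin{thm}\label{B}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq4$, and let $U\subset M$ be open and nonempty. If $\Gamma$ satisfies \eqref{c1} and \eqref{mu}, then $M$ carries a smooth admissible metric which is conformal to $g_0$ on $M\setminus U$.
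\end{thm}

The other does not need \eqref{mu}, and so applies to $\sigma_k$ for all $2\leq k\leq n$.

\begin{thm}\label{C}
Let $M$ be a closed manifold of dimension $n\geq3$, let $\psi\in C^\infty(M)$ be positive, and suppose $(f,\Gamma)$ satisfies \eqref{c1}--\eqref{c3} and \eqref{strict}. For a smooth metric $g_0$ on $M$, the following are equivalent:
\begin{enumerate}
\item[(a)] $g_0$ is a subsolution to \eqref{eq}.
\item[(b)] For each $\alpha\in(0,1)$, $g_0$ is a limit in $C^{1,\alpha}$ of smooth solutions to \eqref{eq}.
\item[(c)] $g_0$ is a limit in $C^1$ of smooth solutions to \eqref{eq}.
\end{enumerate}
In particular, \eqref{eq} has a smooth solution if and only if $M$ has an admissible metric.
\end{thm}

For the $\sigma_k$-Yamabe problem itself, this has the following consequence.

\begin{cor}\label{D}
Let $M$ be a closed manifold of dimension $n\geq3$ and let $2\leq k\leq n$. The set of smooth metrics conformal to a smooth solution of \eqref{sk} is open in the $C^\infty$ topology. For each $\alpha\in(0,1)$, it is $C^{1,\alpha}$-dense in the set of smooth metrics conformal to a $\Gamma_k^+$-admissible metric.
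\end{cor}

A modification of the argument covers the positive cone.

\begin{thm}\label{E}
Theorem \ref{C} remains true if $-A_g$ is replaced by $A_g$ in \eqref{eq} and in the definitions following it. In particular, let $2\leq k\leq n$, and suppose $M$ has a metric with $\lambda(g^{-1}A_g)\in\Gamma_k^+$. Then every positive smooth function on $M$ equals $\sigma_k(\lambda(g^{-1}A_g))$ for some such metric $g$.
\end{thm}

\begin{rmk}
We do not prove a second derivative estimate in a fixed conformal class, and we make no claim that every admissible class contains a smooth solution. We also do not know whether every closed manifold of dimension $n\geq5$ has a $\Gamma_k^+$-admissible metric when $k\geq n/2$.
\end{rmk}

Let us compare these results with earlier work. For $k=1$, the statement \eqref{sk} is Aubin's theorem \cite{Aub} that every closed manifold of dimension $n\geq3$ has a metric of constant negative scalar curvature. The prescribed version is due to Kazdan \& Warner \cite{KW}. Lohkamp \cite{Loh} proved that every such manifold has a metric of negative Ricci curvature, and then \cite{GV03} provides metrics with $\sigma_k(\lambda(-g^{-1}\Ric_g))$ constant. Neither step applies to \eqref{sk} when $k\geq2$. Negative Ricci curvature does not imply $E_g>0$, so it does not give admissibility. Moreover, the second derivative estimate of \cite{GV03} needs a trace term which is absent from \eqref{conf}. We are not aware of an earlier solution to \eqref{sk} with $k\geq2$ on any sphere or torus.

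The difficulty with second derivatives is a real one. Local estimates fail in the negative case, by an example of Sheng, Trudinger \& Wang \cite{STW}. For the $\sigma_k$-Loewner--Nirenberg problem, solutions can fail to be differentiable \cite{LN21,LNX}, and their singular hypersurfaces are studied in \cite{DN26}. Smoothness on bounded convex Euclidean domains was recently proved by Wu \cite{Wu}.

In the positive cone, the $\sigma_k$-Yamabe problem has been solved for locally conformally flat manifolds \cite{GW,LL}, for $k=2$ \cite{CGY,GeW,STW} and for $k\geq n/2$ \cite{GV07,LN14}. Theorem \ref{E} produces metrics of constant $\sigma_k$-curvature in the remaining range $3\leq k<n/2$ as well, though in a nearby conformal class.

We turn to the methods. By \eqref{conf} and \eqref{mu}, a steep conformal factor makes any metric admissible away from the critical points of that factor. This is well known, and steep factors and Morse functions have been used on manifolds with boundary in \cite{DN23,FG,Yuan}. On a closed manifold, critical points of high index cannot be avoided. To prove Theorem \ref{B}, we replace the critical points of index $n$ and $n-1$ by critical submanifolds carrying negative Einstein metrics, which we then shrink. At the other critical points, a warping of the metric is enough.

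Theorem \ref{C} is proved by convex integration, in the spirit of Nash \cite{Nash} and Gromov \cite{Gro}. A rapidly oscillating perturbation of the metric can move the Schouten tensor around a closed loop in a lower level set of $f$. The trace-free directions needed for this are not available within a conformal class. Rather than iterating infinitely often, which would lose smoothness, we remove the error exactly by solving an elliptic equation. Its coefficients oscillate in only one direction, so an estimate of Kim \& Krylov \cite{KK} applies uniformly.

Theorem \ref{B} is proved in Section \ref{s2}. Section \ref{s3} contains the proof of Theorem \ref{C}, followed by those of Theorem \ref{A} and Corollary \ref{D}. Theorem \ref{E} is proved in Section \ref{s4}.

\section{Proof of Theorem \ref{B}}\label{s2}

The following conventions are used in this section and the next.\medskip

\noindent$\bullet$ We write $T_g=-A_g$. This $(0,2)$-tensor is unchanged when $g$ is multiplied by a constant.\medskip

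\noindent$\bullet$ For a symmetric $(0,2)$-tensor $X$, we write $X\in\Gamma_g$ if $\lambda(g^{-1}X)\in\Gamma$. At each point, $\Gamma_g$ is an open convex cone containing the positive definite tensors, and $X\mapsto f(\lambda(g^{-1}X))$ is smooth and concave on it (see \cite{CNS}). In particular $\Gamma_g+\overline{\Gamma_g}\subseteq\Gamma_g$.\medskip

\noindent$\bullet$ Inequalities between symmetric tensors are inequalities of quadratic forms. The letters $C$ and $c$ denote positive constants independent of the parameter $\epsilon$.\medskip

By \eqref{mu}, we can fix $\delta>0$ such that $\frac12(-1,1,\dots,1)-\delta(1,\dots,1)\in\Gamma$. Then $\frac12|du|^2g-du\otimes du-\delta|du|^2g\in\overline{\Gamma_g}$ for every function $u$. By \eqref{conf}, the metric $e^{2u}g$ is therefore admissible at each point where
\begin{equation}\label{crit}
T_g+\nabla_g^2u+\delta|du|_g^2\,g\in\Gamma_g.
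\end{equation}
We will find $g$ and $u$ satisfying \eqref{crit} on all of $M$. In Section \ref{s21} we construct a function with a prescribed type of critical set, and in Section \ref{s22} we construct the metric near this set.

\subsection{A Morse--Bott function with Einstein critical set}\label{s21}

\begin{lem}\label{hyp}
For each $d\geq2$, there is a smooth closed connected hypersurface $\Sigma^d\subset\R^{d+1}$ which carries a metric $h$ (not the induced one) with $\Ric_h=-h$.
\end{lem}

\begin{proof}
For $d=2$, take a surface of genus two.

For $d=3$ we use a standard construction (cf.~\cite{GL}). The knot $9_{46}$ is hyperbolic. It is also doubly slice \cite{Sum}, meaning that it is the transverse intersection of an unknotted $S^2\subset S^4$ with an equatorial $S^3$. The $m$-fold cyclic cover of $S^4$ branched along an unknotted $S^2$ is again $S^4$. It contains, as a smooth hypersurface, the $m$-fold cyclic cover of $S^3$ branched along the knot. For large $m$ the latter is hyperbolic, by Thurston's Dehn surgery theorem \cite{Thu}. Removing from $S^4$ a point not on this hypersurface gives $\Sigma^3\subset\R^4$.

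Finally, a tubular neighbourhood of $\Sigma^d$ is diffeomorphic to $\Sigma^d\times\R$. Hence $\Sigma^d\times\R^{d'+1}$ embeds in $\R^{d+d'+1}$, and so does $\Sigma^d\times\Sigma^{d'}$. The product metric satisfies $\Ric_h=-h$. Every $d\geq2$ is a sum of twos and threes.
\end{proof}

\begin{lem}\label{ridge}
For each $d\geq2$, there is $\phi_0\in C^\infty(\R^{d+1})$ with the following properties. It equals $-|x|^2$ outside a compact set. It equals $\mathrm{const}-t^2$ in a tubular neighbourhood $\Sigma^d\times(-r,r)$ of a copy of $\Sigma^d$, where $t$ is the second coordinate. All its other critical points are nondegenerate, and none is a local maximum.
\end{lem}

\begin{proof}
Place $N=\Sigma^d\times[-2r,2r]$ inside the open unit ball $B$. Set $\phi_0=4r^2-t^2$ on $N$ and $\phi_0=-|x|^2$ outside $B$. The closure of $B\setminus N$ has two components. The inner one is a cobordism from the empty set to a component of $\partial N$, and the outer one is a cobordism from $\partial B$ to the other component of $\partial N$.

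Both cobordisms are connected and have nonempty upper boundary. So each has a Morse function with no critical points of index $d+1$, by \cite[Theorem 8.1]{Mil} applied to the reversed cobordism. We normalise these functions to equal $0$ on $\partial N$ and $-1$ on $\partial B$, and use them to extend $\phi_0$. Along $\partial N\cup\partial B$ the two one-sided normal derivatives are nonzero and have the same sign. We can therefore smooth $\phi_0$ there without creating critical points.
\end{proof}

\begin{lem}\label{MB}
There is $\phi\in C^\infty(M)$ whose critical set is a finite disjoint union of submanifolds $Z\subset U$ of the following form. Each $Z$ has a neighbourhood $\Sigma\times O$, where $O$ is a neighbourhood of the origin in $\R^a\times\R^b$, such that $Z=\Sigma\times\{0\}$ and
\begin{equation*}
\phi=\mathrm{const}-|x|^2+|y|^2,\qquad (x,y)\in O.
\end{equation*}
Moreover, one of the following holds:
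\begin{enumerate}
\item[(I)] $\Sigma=\Sigma^{n-1}$, $a=1$ and $b=0$.
\item[(II)] $\Sigma=\Sigma^{n-2}$ and $a=b=1$.
\item[(III)] $\Sigma$ is a point and $b\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a Morse function. Since $M$ is connected, we may compose with a diffeomorphism so that all critical points lie in $U$.

Near each local maximum, the function is $\mathrm{const}-|x|^2$ in suitable coordinates. Replace $-|x|^2$ by $\rho^2\phi_0(x/\rho)$, where $\rho$ is small and $\phi_0$ is given by Lemma \ref{ridge} with $d=n-1$. This creates a component of type (I). All other critical points are now nondegenerate of index at most $n-1$.

Near each critical point of index $n-1$, the function is $\mathrm{const}-|x|^2+y^2$ with $x\in\R^{n-1}$ and $y\in\R$. Take $\phi_0$ from Lemma \ref{ridge} with $d=n-2\geq2$, and put $w=\phi_0+|x|^2\in C_c^\infty(\R^{n-1})$. Choose $\beta\in C_c^\infty(\R)$ with $\beta=1$ near $0$ and $|\beta'(y)|\sup|w|\leq|y|$, and let
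\begin{equation*}
\phi_1(x,y)=-|x|^2+y^2+\beta(y)w(x).
\end{equation*}
Then $y\,\partial_y\phi_1\geq y^2$, so all critical points of $\phi_1$ lie in $\{y=0\}$. Near this hyperplane, $\phi_1=\phi_0(x)+y^2$. The critical set of $\phi_1$ thus consists of one component of type (II) and finitely many points of type (III). Since $\phi_1=-|x|^2+y^2$ outside a compact set, we can replace $-|x|^2+y^2$ by $\rho^2\phi_1(x/\rho,y/\rho)$ for small $\rho$. The remaining critical points are of type (III) by the Morse lemma.
\end{proof}

\subsection{The metric near the critical set}\label{s22}

~\medskip

\noindent Fix $(\Sigma,a,b)$ of one of the three types, and let $h$ be as in Lemma \ref{hyp}. In type (III) we omit $h$, and in type (I) we omit all terms involving $y$. Choose $\eta\in C_c^\infty(\R^b)$ with $\eta\geq0$ and $\eta(y)=|y|^2$ for $|y|\leq1$. On $\Sigma\times\R^a\times\R^b$, define
\begin{equation*}
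G=h+\big(1+\eta(y)\big)|dx|^2+|dy|^2.
\end{equation*}

\begin{lem}\label{model}
There are constants $\kappa,\Theta>0$ such that the metric $G$ and the function $v=-\frac\kappa2|x|^2+\frac\Theta2|y|^2$ satisfy \eqref{crit} on all of $\Sigma\times\R^a\times\R^b$.
\end{lem}

\begin{proof}
We first check that
\begin{equation}\label{core}
T_G+|dy|^2\in\Gamma_G\quad\text{on }\{y=0\}.
\end{equation}
In type (I), $T_G$ has eigenvalues $\frac{1}{2(n-2)}(-1,1,\dots,1)$, and we use \eqref{mu}. In type (II), the surface $(1+y^2)dx^2+dy^2$ has curvature $-1$ along $y=0$. So there $\Ric_G=-G$ and $T_G=\frac{1}{2(n-1)}G$. In type (III), along $y=0$ we have $\Ric_G=-b|dx|^2-a|dy|^2$ and $a+b=n$, whence
\begin{equation*}
(n-1)(n-2)T_G=b(b-1)|dx|^2+a(a-1)|dy|^2.
\end{equation*}
As $b\geq2$, the tensor $T_G+|dy|^2$ is positive definite. This proves \eqref{core}.

Now let $v_1=\frac12|x|^2$ and $v_2=\frac12|y|^2$. With respect to $G$,
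\begin{equation*}
\nabla^2v_1=|dx|^2-\frac{d\eta\otimes dv_1+dv_1\otimes d\eta}{2(1+\eta)},\qquad\nabla^2v_2=|dy|^2+\tfrac12(y\cdot D\eta)|dx|^2,
\end{equation*}
and $|dv|^2=\kappa^2|dv_1|^2+\Theta^2|y|^2$. By Young's inequality,
\begin{equation*}
\kappa\nabla^2v_1\leq\big(\kappa+\kappa|d\eta||dv_1|\big)G\leq\Big(\kappa+\delta\kappa^2|dv_1|^2+\frac{|d\eta|^2}{4\delta}\Big)G.
\end{equation*}
It follows that
\begin{equation}\label{low}
T_G+\nabla^2v+\delta|dv|^2G\geq T_G+\Theta\nabla^2v_2+\Big(\delta\Theta^2|y|^2-\kappa-\frac{|d\eta|^2}{4\delta}\Big)G.
\end{equation}

The right hand side is invariant under translations in $x$, and $\Sigma$ is compact. Since $d\eta=0$ at $y=0$, \eqref{core} gives $\kappa,r\in(0,1)$ such that
\begin{equation*}
T_G+|dy|^2-\Big(\kappa+\frac{|d\eta|^2}{4\delta}\Big)G\in\Gamma_G\quad\text{for }|y|\leq r.
\end{equation*}
In this region $\nabla^2v_2=|dy|^2+|y|^2|dx|^2\geq|dy|^2$, so \eqref{crit} holds there for every $\Theta\geq1$.

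The tensors $T_G$, $\nabla^2v_2$ and $d\eta$ are bounded, because $\eta$ has compact support. So for $|y|\geq r$, the right hand side of \eqref{low} is at least $(\delta r^2\Theta^2-C\Theta-C)G$, with $C$ independent of $\Theta$. This is positive definite once $\Theta$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\phi$ be as in Lemma \ref{MB}. Near each critical component, rescale the coordinates $x$ and $y$ so that $\phi=\mathrm{const}+v$, with $v$ as in Lemma \ref{model}. Let $B_\rho\subset\R^{a+b}$ be the ball of radius $\rho$ about the origin. Choose $\rho$ so small that the sets $\Sigma\times B_{3\rho}$ lie in these neighbourhoods, are disjoint, and are contained in $U$.

Fix a metric $g_1$ which equals $g_0$ outside $U$ and equals $h+|dx|^2+|dy|^2$ on each $\Sigma\times B_{2\rho}$. Fix also $\zeta\in C_c^\infty(B_{2\rho})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_\rho$. For small $\epsilon>0$, define
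\begin{equation*}
g_\epsilon=\epsilon^{2\zeta}h+\big(1+\zeta\,\eta(y/\epsilon)\big)|dx|^2+|dy|^2\quad\text{on each }\Sigma\times B_{2\rho},
\end{equation*}
and $g_\epsilon=g_1$ elsewhere. We claim that $g_\epsilon$ and $u=\epsilon^{-2}\phi$ satisfy \eqref{crit} on $M$.

On $\Sigma\times B_\rho$, the dilation $(x,y)\mapsto(x/\epsilon,y/\epsilon)$ pulls $\epsilon^2G$ back to $g_\epsilon$, and pulls $v$ back to $u$ up to a constant. Condition \eqref{crit} is unchanged when the metric is multiplied by a constant. So it holds on $\Sigma\times B_\rho$ by Lemma \ref{model}.

On the complement of the sets $\Sigma\times B_\rho$, we claim that
\begin{equation}\label{out}
|T_{g_\epsilon}|_{g_\epsilon}\leq C\epsilon^{-2},\qquad|\nabla^2_{g_\epsilon}\phi|_{g_\epsilon}\leq C\epsilon^{-1},\qquad|d\phi|^2_{g_\epsilon}\geq c.
\end{equation}
This is clear where $g_\epsilon=g_1$. On $\Sigma\times(B_{2\rho}\setminus B_\rho)$, the metric is a warped product $\bar g+s^2h$ with $s=\epsilon^\zeta\geq\epsilon$. The base metric $\bar g$ is uniformly equivalent to the Euclidean one, and its derivatives of order $j=1,2$ are $O(\epsilon^{-j})$. The first two coordinate derivatives of $\log s$ are $O(|\log\epsilon|)$. With $d=\dim\Sigma$, and with derivatives on the right taken with respect to $\bar g$,
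\begin{align*}
\Ric_{g_\epsilon}&=\Ric_{\bar g}-\frac{d}{s}\nabla^2s-\Big(\frac1{s^2}+\frac{\Delta s}{s}+(d-1)\frac{|ds|^2}{s^2}\Big)s^2h,\\
\nabla^2_{g_\epsilon}\phi&=\nabla^2\phi+\langle d\log s,d\phi\rangle\,s^2h.
\end{align*}
These formulas give the first two bounds in \eqref{out}. The third holds because $\phi$ is a function on the base with no critical points in this region.

By \eqref{out}, outside the sets $\Sigma\times B_\rho$ we have
\begin{equation*}
T_{g_\epsilon}+\nabla_{g_\epsilon}^2u+\delta|du|_{g_\epsilon}^2g_\epsilon\geq\big(c\delta\epsilon^{-4}-C\epsilon^{-3}\big)g_\epsilon,
\end{equation*}
which is positive definite for small $\epsilon$. Thus $e^{2u}g_\epsilon$ is admissible on $M$, and it is conformal to $g_0$ outside $U$.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s3}

For an admissible metric $g$, write $\F(g)=f(\lambda(g^{-1}T_g))$. We will lower $\F(g)$ to $\psi$ in finitely many steps, each of which subtracts the square of a function supported in one chart. Section \ref{s31} carries out such a step approximately, and Section \ref{s32} provides the tool for removing the error.

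\subsection{Oscillating metrics}\label{s31}

~\medskip

\noindent Let $g$ be a smooth admissible metric and let $V\subset M$ be a coordinate ball with coordinates $x^1,\dots,x^n$. Let $\chi\in C_c^\infty(V)$ satisfy $\chi^2<\F(g)$, and put $\xi=dx^1$. In this subsection we abbreviate $f(\lambda(g^{-1}X))$ to $f(X)$.

\begin{lem}\label{loop}
There is a smooth family of symmetric tensors $P(x,\theta)$, for $x\in V$ and $\theta\in\R/\Z$, which vanishes where $\chi=0$ and satisfies
\begin{equation*}
T_g+P\in\Gamma_g,\qquad f(T_g+P)=\F(g)-\chi^2,\qquad\int_0^1P\,d\theta=0.
\end{equation*}
It has the form $P=H+w\,\xi\otimes\xi$, where $w$ is scalar, $\tr_gH=0$ and $H(\xi^\sharp,\cdot)=0$.
\end{lem}

\begin{proof}
Write $T=T_g(x)$, and let $F$ be the differential of $f$ at $T$. Then $F(\xi\otimes\xi)>0$ by \eqref{c3}, and $F(T)=f(T)>0$ by homogeneity. Choose a smooth orthonormal coframe $e^1=\xi/|\xi|,e^2,\dots,e^n$ on $V$. For $\omega\in\R/2\pi\Z$, set
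\begin{align*}
H_\omega&=\cos\omega\,(e^2\otimes e^2-e^3\otimes e^3)+\sin\omega\,(e^2\otimes e^3+e^3\otimes e^2),\\
Y_\omega&=H_\omega-\frac{F(H_\omega)}{F(\xi\otimes\xi)}\,\xi\otimes\xi.
\end{align*}
Then $Y_\omega\neq0$, $F(Y_\omega)=0$ and $\int_0^{2\pi}Y_\omega\,d\omega=0$.

Let $I\ni0$ be the open interval of those $s$ for which $T+sY_\omega\in\Gamma_g$, and let
\begin{equation*}
m(s)=f(T)-f(T+sY_\omega),\qquad s\in I.
\end{equation*}
We have $m(0)=m'(0)=0$. Since $F(T+sY_\omega)\neq0=F(Y_\omega)$, the tensor $Y_\omega$ is never a multiple of $T+sY_\omega$. Hence $m''>0$ on $I$ by \eqref{strict}. As $m<f(T)$, the interval $I$ is bounded, and by \eqref{c3} $m$ tends to $f(T)$ at both ends.

By Taylor's formula, $m(s)=s^2q(x,\omega,s)$ with $q$ smooth and positive. The map $s\mapsto s\sqrt q$ has derivative $\sqrt q>0$ at $s=0$, and derivative $m'/(2s\sqrt q)>0$ elsewhere. It is thus a diffeomorphism from $I$ onto $(-f(T)^{1/2},f(T)^{1/2})$. Consequently $s\sqrt q=\chi(x)$ has a unique solution $s=s(x,\omega)$, and this solution is smooth. We can write $s=\chi\rho$, where $\rho=q(x,\omega,s(x,\omega))^{-1/2}$ is smooth and positive. By construction,
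\begin{equation*}
f(T+\chi\rho Y_\omega)=f(T)-\chi^2.
\end{equation*}

Finally, reparametrise the circle by $\theta=c(x)\int_0^\omega\rho(x,\omega')^{-1}d\omega'$, where $c(x)$ is chosen so that $\theta=1$ at $\omega=2\pi$. Let $P=\chi\rho Y_\omega$, regarded as a function of $(x,\theta)$. Then $\int_0^1P\,d\theta=c\chi\int_0^{2\pi}Y_\omega\,d\omega=0$.
\end{proof}

Both $H$ and $w$ have mean zero in $\theta$. Let $\gamma(x,\theta)$ be the periodic solution with mean zero of
\begin{equation*}
\partial_\theta^2\gamma=2(n-2)|\xi|^{-2}H+2wg.
\end{equation*}
It is smooth and vanishes where $\chi=0$. For small $\epsilon>0$ we may therefore define a smooth metric on $M$ by
\begin{equation}\label{geps}
g_\epsilon=g+\epsilon^2\gamma(x,x^1/\epsilon).
\end{equation}

\begin{lem}\label{osc}
The $2$-jet of $g_\epsilon$ is a smooth function of $(x,\theta,\epsilon)$, evaluated at $\theta=x^1/\epsilon$. At $\epsilon=0$ this function equals
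\begin{equation}\label{jet}
\big(g,\ \partial g,\ \partial^2g+\xi\otimes\xi\otimes\partial_\theta^2\gamma\big),
\end{equation}
and the tensor $T$ computed from the jet \eqref{jet} is $T_g+P$. In particular, as $\epsilon\to0$ the metrics $g_\epsilon$ are admissible, are bounded in $C^2$, converge to $g$ in $C^1$, and satisfy $\F(g_\epsilon)=\F(g)-\chi^2+O(\epsilon)$.
\end{lem}

\begin{proof}
Only the value of $T$ needs to be checked. In coordinates,
\begin{equation*}
\Ric_{ij}=\tfrac12g^{lm}\big(\partial_l\partial_ig_{mj}+\partial_l\partial_jg_{mi}-\partial_l\partial_mg_{ij}-\partial_i\partial_jg_{lm}\big)+Q_{ij}(g,\partial g).
\end{equation*}
With $K=\partial_\theta^2\gamma$, passing from the jet of $g$ to \eqref{jet} therefore changes the Ricci tensor by
\begin{equation*}
\tfrac12\big(\xi\otimes K(\xi^\sharp)+K(\xi^\sharp)\otimes\xi-|\xi|^2K-(\tr_gK)\,\xi\otimes\xi\big)=-(n-2)P-w|\xi|^2g.
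\end{equation*}
Taking the trace, the scalar curvature changes by $-2(n-1)w|\xi|^2$. Hence the Schouten tensor changes by $-P$.
\end{proof}

\subsection{Equations oscillating in one direction}\label{s32}

~\medskip

\noindent We use the following case of the main result of Kim \& Krylov \cite{KK}.

\begin{thm}[\cite{KK}]\label{KK}
Let $2<p<\infty$. Let $a^{ij}$ be bounded, measurable and uniformly elliptic on $\R^n$, and Lipschitz in $(x^2,\dots,x^n)$ uniformly in $x^1$. Then for all $u\in W^{2,p}(\R^n)$,
\begin{equation*}
\|u\|_{W^{2,p}}\leq C\big(\|a^{ij}\partial_i\partial_ju\|_{L^p}+\|u\|_{L^p}\big),
\end{equation*}
where $C$ depends only on $n$, $p$, the ellipticity constants and the Lipschitz constant.
\end{thm}

Write $Ju=(u,\nabla u,\nabla^2u)$, with derivatives taken with respect to $g$.

\begin{lem}\label{ift}
Let $\Psi(x,\theta,\epsilon,J)$ be a smooth real function of $x\in M$, $\theta\in\R/\Z$, and small $\epsilon$ and $J$. Assume it is independent of $\theta$ for $x$ outside a compact subset of $V$. Suppose that $\Psi(x,\theta,0,0)=0$, and that the differential of $\Psi$ in $J$ at $(x,\theta,0,0)$ is
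\begin{equation}\label{lin}
a^{ij}(x,\theta)\nabla_i\nabla_ju+b^i(x,\theta)\nabla_iu-c(x,\theta)u,\qquad\text{with }(a^{ij})>0\text{ and }c>0.
\end{equation}
Then for all small $\epsilon>0$ there is $u\in C^\infty(M)$ with $\|u\|_{C^2}\leq\epsilon^{1/2}$ and
\begin{equation*}
\Psi(x,x^1/\epsilon,\epsilon,Ju)=0\quad\text{on }M.
\end{equation*}
\end{lem}

\begin{proof}
We use the H\"older norms adapted to the scale $\epsilon$,
\begin{equation*}
\|w\|_0=\sup|w|+\epsilon^{1/2}[w]_{C^{1/2}},\qquad\|u\|_2=\|u\|_0+\|\nabla u\|_0+\|\nabla^2u\|_0.
\end{equation*}
Let $L$ be the operator \eqref{lin} with $\theta=x^1/\epsilon$. It is uniformly elliptic and its coefficients are bounded in $\|\cdot\|_0$, uniformly in $\epsilon$. Since $c>0$, the maximum principle and Schauder theory \cite{GT} show that $L:C^{2,1/2}(M)\to C^{1/2}(M)$ is invertible, with $\sup|u|\leq C\sup|Lu|$. We claim that
\begin{equation}\label{inv}
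\|u\|_2\leq C\epsilon^{-1/4}\|Lu\|_0.
\end{equation}

Cover $M$ by $V$ and by finitely many coordinate balls on which $L$ does not depend on $\epsilon$. On compact subsets of $V$, the leading coefficients are Lipschitz in $(x^2,\dots,x^n)$ uniformly in $\epsilon$. Multiply $u$ by a partition of unity, and extend the leading coefficients to $\R^n$ by interpolating with $\delta^{ij}$. Apply Theorem \ref{KK} with $p=4n$, and absorb the first order terms by interpolation. Together with Morrey's inequality, this gives
\begin{equation}\label{w2p}
\|u\|_{C^{1,3/4}}\leq C\|u\|_{W^{2,p}}\leq C\big(\|Lu\|_{L^p}+\|u\|_{L^p}\big)\leq C\sup|Lu|.
\end{equation}
In particular $\|u\|_0+\|\nabla u\|_0\leq C\|Lu\|_0$, and in each chart $\|a^{ij}\partial_i\partial_ju\|_0\leq C\|Lu\|_0$.

Consider a coordinate ball of radius $2\epsilon$, and let $\ell$ be the first order Taylor polynomial of $u$ at its centre. By \eqref{w2p}, $|u-\ell|\leq C\epsilon^{7/4}\sup|Lu|$ on this ball. We apply the interior Schauder estimate to $u-\ell$, after rescaling the ball to unit size. On the concentric ball of radius $\epsilon$, it gives
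\begin{equation*}
\sup|\partial^2u|+\epsilon^{1/2}[\partial^2u]_{C^{1/2}}\leq C\big(\epsilon^{-2}\epsilon^{7/4}+1\big)\|Lu\|_0.
\end{equation*}
For pairs of points at distance at least $c\epsilon$, the H\"older quotient is controlled by the supremum. This proves \eqref{inv}.

Now let $N(u)=\Psi(x,x^1/\epsilon,\epsilon,Ju)-Lu$, and let $\mathcal B=\{u\in C^{2,1/2}(M):\|u\|_2\leq\epsilon^{1/2}\}$. The norm $\|\cdot\|_0$ is submultiplicative up to a constant. Also, any fixed smooth function of $(x,x^1/\epsilon,\epsilon,Ju)$ is bounded in this norm, uniformly in $\epsilon$ and $u\in\mathcal B$. By Taylor's formula in $(\epsilon,J)$, we obtain
\begin{equation*}
\|N(0)\|_0\leq C\epsilon,\qquad\|N(u)-N(\tilde u)\|_0\leq C\epsilon^{1/2}\|u-\tilde u\|_2\quad\text{for }u,\tilde u\in\mathcal B.
\end{equation*}
By \eqref{inv}, the map $u\mapsto-L^{-1}N(u)$ sends $\mathcal B$ into $\{\|u\|_2\leq C\epsilon^{3/4}\}$ and has Lipschitz constant at most $C\epsilon^{1/4}$. For small $\epsilon$ it therefore has a fixed point $u\in\mathcal B$, which solves the equation. The equation is elliptic at $u$ and $u\in C^{2,1/2}$, so $u$ is smooth by elliptic regularity.
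\end{proof}

\subsection{Conclusion of the proofs}

~\medskip

\noindent Fix coordinate balls $V_1,\dots,V_m$ and functions $\zeta_j\in C_c^\infty(V_j)$ with $\sum_j\zeta_j^2=1$ on $M$.

\begin{proof}[Proof of Theorem \ref{C}]
We first make the step of Section \ref{s31} exact. Let $g$, $V$ and $\chi$ be as there, let $g_\epsilon$ be given by \eqref{geps}, and put $\psi'=\F(g)-\chi^2>0$. By Lemma \ref{osc}, the expression $\F(e^{2u}g_\epsilon)-\psi'$ has the form $\Psi(x,x^1/\epsilon,\epsilon,Ju)$, with $\Psi$ smooth and $\Psi(x,\theta,0,0)=0$. By \eqref{conf}, its differential in $J$ at $(x,\theta,0,0)$ is
\begin{equation}\label{conflin}
a^{ij}\nabla_i\nabla_ju-2\psi'u,
\end{equation}
where $a^{ij}$ is the differential of $f$ at $T_g+P$ and is positive definite.

Lemma \ref{ift} now gives smooth admissible metrics $\hat g_\epsilon=e^{2u}g_\epsilon$ with
\begin{equation}\label{step}
\F(\hat g_\epsilon)=\F(g)-\chi^2.
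\end{equation}
They are bounded in $C^2$ and converge to $g$ in $C^1$. Hence they converge to $g$ in $C^{1,\alpha}$ for every $\alpha\in(0,1)$.\medskip

\noindent\textit{(a) implies (b).} Multiplying $g_0$ by a constant slightly less than one, we may assume that $\F(g_0)>\psi$. Let $\chi_j=\zeta_j(\F(g_0)-\psi)^{1/2}$. Apply \eqref{step} successively with $\chi_1,\dots,\chi_m$, each time to the smooth metric produced by the previous step. The $j$'th metric satisfies $\F=\psi+\sum_{i>j}\chi_i^2$, so the last one solves \eqref{eq}. At each step we may take $\epsilon$ as small as we wish, so this solution can be made arbitrarily close to $g_0$ in $C^{1,\alpha}$.\medskip

\noindent It is clear that (b) implies (c).\medskip

\noindent\textit{(c) implies (a).} Let $g_j\to g_0$ in $C^1$, where each $g_j$ solves \eqref{eq}. Put $B_j=(g_0^{-1}g_j)^{-1/2}$ and $X_j=T_{g_j}(B_j\cdot,B_j\cdot)$. Then $B_j\to\operatorname{Id}$ in $C^1$, and $\lambda(g_0^{-1}X_j)=\lambda(g_j^{-1}T_{g_j})$. The tensor $X_j$ is affine in $\partial^2g_j$, and the coefficients of $\partial^2g_j$ converge in $C^1$. Integrating by parts once, we see that $X_j\to T_{g_0}$ in the sense of distributions.

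Regard these tensors as matrices in a local $g_0$-orthonormal frame. Let $\zeta\geq0$ be a test function with integral one. By Jensen's inequality, the eigenvalues of $\int\zeta X_j$ lie in $\overline\Gamma$, and $f(\lambda(\int\zeta X_j))\geq\int\zeta\psi$. Let $j\to\infty$, and then let $\zeta$ concentrate at a point. We find that $\lambda(g_0^{-1}T_{g_0})\in\overline\Gamma$ and $f(\lambda(g_0^{-1}T_{g_0}))\geq\psi>0$. Since $f=0$ on $\partial\Gamma$, the metric $g_0$ is a subsolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Theorem \ref{B}, applied on each component of $M$, gives an admissible metric. A small constant multiple of it is a subsolution, and Theorem \ref{C} then gives a smooth solution. The last statement follows from Example 1, since $2\leq k<n/2$ implies $n\geq5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
At a smooth solution, the linearisation of $\F$ in conformal directions has the form \eqref{conflin} with $\psi'=1$. It is therefore invertible from $C^{2,\alpha}(M)$ to $C^\alpha(M)$. Openness follows from the implicit function theorem and elliptic regularity.

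For density, suppose $e^{2u}g_0$ is admissible. After subtracting a constant from $u$, it is a subsolution. By Theorem \ref{C} there are smooth solutions $g_j\to e^{2u}g_0$ in $C^{1,\alpha}$, and then $e^{-2u}g_j\to g_0$ in $C^{1,\alpha}$.
\end{proof}

\section{Proof of Theorem \ref{E}}\label{s4}

In this section $T_g=A_g$, and $\F(g)$ is defined accordingly. Lemma \ref{loop} is unchanged, and Lemma \ref{osc} holds once $\gamma$ is replaced by $-\gamma$. The proof that (c) implies (a) is also unchanged. The only new difficulty is that \eqref{conflin} becomes
\begin{equation}\label{poslin}
-a^{ij}\nabla_i\nabla_ju-2\psi'u,
\end{equation}
which may have a kernel. We correct the sign of the zeroth order term by adding a variation in the direction of a nearby metric on which $\F$ is larger.

\begin{proof}[Proof of Theorem \ref{E}]
It remains to show that (a) implies (b), and we may assume that $\F(g_0)\geq\psi+3c_0$ for a constant $c_0>0$. We make $2m$ steps, passing twice through the charts $V_1,\dots,V_m$. By taking $\epsilon$ small at each step, we keep all the metrics within a distance $\tau$ of $g_0$ in $C^{1,\alpha}$. Here $\tau>0$ is small and will be restricted below.

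In the first $m$ steps we use only Lemma \ref{osc}, with $\chi_j^2=2c_0\zeta_j^2$. This gives a smooth metric $g_1$ with
\begin{equation*}
\psi<\F(g_1)\leq\F(g_0)-c_0.
\end{equation*}
In the last $m$ steps we use $\chi_j=\zeta_j(\F(g_1)-\psi)^{1/2}$. We will make each of these steps exact by a correction which tends to zero in $C^2$ as $\epsilon\to0$. The final metric is then a solution.

We first note that all the metrics, and all the jets \eqref{jet}, can be bounded in $C^2$ by a constant $K$ which is independent of $\tau$. Indeed, suppose the current metric $g$ satisfies $\|g\|_{C^2}\leq K_j$. Since $\F(g)\geq\psi$, the eigenvalues of $T_g$ lie in a compact subset of $\Gamma$ determined by $K_j$. The tensor $P$ of Lemma \ref{loop} satisfies $F(P)=0$ and $T_g+P\in\Gamma_g$. By \eqref{strict} and compactness, $f(T_g)-f(T_g+sY)\geq c\min(s,s^2)$ for unit tensors $Y\in\ker F$ and $s\geq0$, as long as $T_g+sY\in\Gamma_g$. Hence $|P|\leq C(K_j)$. The jet \eqref{jet} is thus bounded in terms of $K_j$, and so is the $C^2$ norm of the next metric when $\epsilon$ is small. Induction on $j$ gives $K$.

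Now consider one of the last $m$ steps. Let $g$ be the current metric, and let $\psi'=\F(g)-\chi^2$, so that $\psi\leq\psi'\leq\F(g_0)-c_0$. Fix $\Lambda$ with $\Lambda c_0\geq2\max\F(g_0)+2$. We look for the corrected metric in the form
\begin{equation*}
\hat g=e^{2u}g_\epsilon+\Lambda u\,(g_0-g_\epsilon).
\end{equation*}
By Lemma \ref{osc}, $\F(\hat g)-\psi'$ has the form $\Psi(x,x^1/\epsilon,\epsilon,Ju)$ with $\Psi$ smooth and $\Psi(x,\theta,0,0)=0$. We compute its differential in $J$ at $(x,\theta,0,0)$. The term $e^{2u}g_\epsilon$ contributes \eqref{poslin}.

For the other term, write $\F(g)=\G(g,\partial g,\partial^2g)$ in the fixed charts. The function $\G$ is concave in its last argument, because $T_g$ is affine in $\partial^2g$. Let $\mathbf j=(g,\partial g,\mathbf j_2)$ be the jet \eqref{jet}, so that $\G(\mathbf j)=\psi'$, and let $\G_2$ be the derivative of $\G$ in its last argument. Since $\|g_0-g\|_{C^1}\leq\tau$, the second term contributes
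\begin{equation*}
\Lambda u\,\G_2(\mathbf j)\cdot(\partial^2g_0-\mathbf j_2)
\end{equation*}
plus a linear expression in $Ju$ whose coefficients are at most $C\Lambda\tau$. Here $C$ depends on $K$ but not on $\tau$. For small $\tau$ the jet $(g,\partial g,\partial^2g_0)$ is admissible, and concavity gives
\begin{equation*}
\G_2(\mathbf j)\cdot(\partial^2g_0-\mathbf j_2)\geq\G(g,\partial g,\partial^2g_0)-\psi'\geq c_0-C\tau.
\end{equation*}

The eigenvalues of $a^{ij}$ in \eqref{poslin} have a positive lower bound depending on $K$ but not on $\tau$. So if $\tau$ is small in terms of $K$ and $\Lambda$, the differential of $-\Psi$ has the form \eqref{lin}, with positive definite leading coefficients and with
\begin{equation*}
c\geq\Lambda c_0-2\psi'-C\Lambda\tau\geq1.
\end{equation*}
Lemma \ref{ift}, applied to $-\Psi$, gives a smooth $u$ with $\F(\hat g)=\psi'$ and $\|u\|_{C^2}\leq\epsilon^{1/2}$. Since $g_\epsilon$ is bounded in $C^2$, we have $\hat g-g_\epsilon\to0$ in $C^2$, as required.

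After $2m$ steps we obtain a smooth solution within a distance $\tau$ of $g_0$ in $C^{1,\alpha}$. As $\tau$ can be taken arbitrarily small, this proves (b).
\end{proof}

\end{document}
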